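# The categorical local Langlands conjecture for $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the categorical local Langlands conjecture of Fargues and Scholze for $\mathrm{GL}_n$ over a $p$-adic field, with $\overline{\mathbb Q}_\ell$-coefficients, for all $n$ and over the whole stack of $L$-parameters. The proof is an induction on $n$ starting from Zou's theorem for tori. Its main tool is a Rankin–Selberg unfolding on the Fargues–Fontaine curve. It does not use the compatibility with spectral Eisenstein series on which the theorem of Hansen and Mann is conditional.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite with residue field $\mathbb F_q$, let $\ell\ne p$, and put $\Lambda=\overline{\mathbb Q}_\ell$, with a fixed $\sqrt q$. Let $\mathrm{Bun}_n$ be the stack of rank $n$ bundles on the Fargues–Fontaine curve, and $\mathrm{Par}_n$ the stack of $n$-dimensional $L$-parameters over $\Lambda$. Let $U\subset \mathrm{GL}_n$ be the upper unitriangular group. A nontrivial smooth character $\psi$ of $F$ defines the Whittaker sheaf
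$$W=i_{1!}\,\text{c-Ind}_{U(F)}^{\mathrm{GL}_n(F)}\psi .$$
The spectral action of [FS] gives a functor
$$a:\mathrm{QCoh}(\mathrm{Par}_n)\to D(\mathrm{Bun}_n,\Lambda),\qquad \mathcal F\mapsto \mathcal F*W .$$
Let $c$ be its right adjoint.

**Theorem A.** *For every $n$, the functor $a$ is fully faithful, and $c$ restricts to a $\mathrm{Perf}(\mathrm{Par}_n)$-linear equivalence*
$$D(\mathrm{Bun}_n,\Lambda)^\omega\ \xrightarrow{\ \sim\ }\ D^{b,\mathrm{qc}}_{\mathrm{coh}}(\mathrm{Par}_n).$$
*Its ind-extension $D(\mathrm{Bun}_n,\Lambda)\simeq\mathrm{IndCoh}(\mathrm{Par}_n)$ sends $W$ to $\mathcal O$.*

This is [FS, Conjecture X.1.4] for $\mathrm{GL}_n$. Two consequences are immediate.

- For every $b\in B(\mathrm{GL}_n)$, the functor $i_{b!}$ embeds the derived category of smooth representations of $G_b(F)$ into $\mathrm{IndCoh}(\mathrm{Par}_n)$.
- Every parameter $x:\operatorname{Spec}\Lambda\to\mathrm{Par}_n$, semisimple or not, has a Hecke eigensheaf $a(x_*\Lambda)$ with one-dimensional Whittaker coefficient.

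**Previous results.** Zou proved the conjecture for tori, with integral coefficients [Z1]. For $\mathrm{GL}_n$ it was known over the irreducible parameters (see [AL1]) and, more generally, over parameters of Langlands–Shahidi type, by work of Nguyen [N] and Zou [Z2]. Over $\Lambda$, that locus contains no singular point of $\mathrm{Par}_n$ and no parameter with nonzero monodromy.

Ben-Zvi, Chen, Helm and Nadler embedded the representations of $\mathrm{GL}_n(F)$ into $\mathrm{IndCoh}(\mathrm{Par}_n)$ [BCHN]. Zhu proved a tame equivalence for a schematic version of the automorphic category [Zh]. That category is identified with $D(\mathrm{Bun}_n)$ for torsion coefficients in [GHILZ], where compatibility with the spectral action is left as a conjecture.

The strongest previous result is due to Hansen and Mann [HM, Theorem 1.1.1]. They prove Theorem A *assuming* that $c$ intertwines geometric and spectral Eisenstein series. They describe this hypothesis as work in progress with Hamann, announced for $n=2$ by Hamann and Imai.

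**What is new.** Theorem A is unconditional. We neither assume nor prove the Eisenstein hypothesis. We do not treat integral coefficients or other groups.

**Outline.** There are four steps.

1. Pull sheaves back to the stack of bundles with a nonzero section. The nondegenerate part of the Fourier expansion of a sheaf $B$ is determined by $cB$. For bundles of large degree, the other parts contribute to Ext groups only in high cohomological degree. Hence $c$ is fully faithful on objects of finite length (§5).
2. A duality argument then gives $cW=\mathcal O$ (§6).
3. A Hecke kernel built from Iwahori–Whittaker averaging annihilates $\ker c$. This forces $cB$ to be coherent for compact $B$ (§7).
4. The same kernel, applied to Eisenstein series, gives essential surjectivity (§8).

The Fourier expansion is that of Bernstein–Zelevinsky, Drinfeld and Laumon [BZ, La, FGV]. Anschütz and Le Bras brought it to the Fargues–Fontaine curve [AL2]. Step 1 is inspired by Lysenko [Ly] and Beraldo [Be]. Step 3 is an analogue of a theorem of Færgeman and Raskin [FR], and uses the idea of [BGMRR].

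## 2. Conventions and cited results

All functors, including $\operatorname{Hom}$, are derived. A *filtration* is a finite iterated extension.

### 2.1. Sheaves

We use the six-functor formalism of [HHS]: Scholze's motivic sheaves [S], base changed to $\Lambda$ along the étale realization. On $\mathrm{Bun}_n$ it gives the category $D_{\rm lis}$ of [FS]. We work over $\operatorname{Spd}\mathbb C_p$, again base changing along the étale realization, so that $D(*)=D(\Lambda)$. This leaves $D(\mathrm{Bun}_n)$ unchanged and provides a point $\infty$ of the curve, with uniformizer $t$.

We freely use the following facts from [FS, S].

- Excision holds, and geometric stalks are conservative.
- The categorical Künneth formula holds for $\mathrm{Bun}_n$ and for classifying stacks of $p$-adic groups.
- $\mathrm{Div}^1$ is proper and smooth of dimension one. If $E$ has positive slopes, the Banach–Colmez spaces $H^0(E)$ and $H^1(E^\vee)$ are separated and smooth, with the homology of a point.
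- Representations of the $r$-fold product of the Weil–Deligne group form a full subcategory of $D((\mathrm{Div}^1)^r)$. We call its objects *lisse*.
- Geometric Satake $V\mapsto\mathcal S_V$ is compatible with constant terms, and Hecke operators $T_V$ are lisse in their legs.

Unless the legs move, $T_V$ is taken at $\infty$. We let $T_{\rm std}$ raise the degree. The other convention differs by the Chevalley involution of $\mathrm{Par}_n$, which does not affect Theorem A.

A *twist* is a product of powers of the character $|\cdot|$, pulled back from copies of $\mathrm{Bun}_1$ or $\mathrm{Div}^1$. Tate twists along legs have this form. Up to shift, so do the dualizing sheaves of Banach–Colmez spaces and of $\mathrm{Bun}_P$ [HI]. We write $\approx$ for an isomorphism up to twists. The exponents of the twists coming from $\mathrm{Bun}_1$ will depend only on ranks.

### 2.2. Inputs

It suffices to treat one connected component $X$ of $\mathrm{Par}_n$. Let $D$ be the corresponding factor of $D(\mathrm{Bun}_n)$, and let $Z=\mathcal O(X)$. When working in $D$, we write $W$ for its summand in $D$.

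**(I1)** [FS, DHKM, HKW] An object $B$ is compact if and only if its stalks $i_b^*B$ are compact and almost all zero. Hecke operators and the left adjoints $i_{b\sharp}$ of $i_b^*$ preserve compactness. For compact $B',B\in D$, the complex $\operatorname{Hom}(B',B)$ is bounded, with finitely generated cohomology over $Z$. For each $b$, finitely many Bernstein blocks of $G_b(F)$ lie over $X$. By [Z1, §5], $Z$ acts through excursion operators, and the spectral action matches central weights with degrees.

**(I2)** Let $\mathrm{Wh}$ denote $(U(F),\psi)$-coinvariants. Let $\mathrm{Mir}\subset\mathrm{GL}_n(F)$ be the stabilizer of $e_1$, and put $\tau=\text{c-Ind}_{U(F)}^{\rm Mir}\psi$. Then $\operatorname{Hom}_{\rm Mir}(\tau,-)\cong\mathrm{Wh}$ [BZ, §3]. On each Bernstein block of $\mathrm{GL}_n(F)$, the Whittaker representation is finitely generated and projective, and it corepresents $\mathrm{Wh}$ ([BH] and [H, Appendix]). Thus $c$ preserves colimits, is $\mathrm{QCoh}(X)$-linear, and satisfies
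$$R\Gamma(X,V\otimes cB)=\mathrm{Wh}(T_VB).$$
Here $\mathrm{Wh}$ is applied to the stalk at the trivial bundle.

**(I3)** [HHS, Theorem 1.2.1] The functor $\mathrm{Eis}_P=\mathrm{Eis}_{P!}$ preserves compactness. Its right adjoint $\mathrm{CT}_{P*}$ is isomorphic to $\mathrm{CT}_{P^-!}$. Constant terms of compact objects are compact on each connected component.

For $P$ of type $(k,n-k)$, a subscript $e$ denotes the part where the rank $k$ subbundle has degree $e$. Degrees of subbundles of a given bundle are bounded above. So for compact $B$,
$$(\mathrm{CT}_{P!}B)_e=0\ \text{ for } e\gg0,\qquad(\mathrm{CT}_{P*}B)_e=0\ \text{ for } e\ll0. \tag{1}$$

**(I4)** [AL1, Z2] For an irreducible $k$-dimensional parameter $\sigma$ and $e\in\mathbb Z$, there is an irreducible representation $\Pi(\sigma,e)$ on the semistable stratum of degree $e$ in $\mathrm{Bun}_k$, such that
$$T_{\rm std}\Pi(\sigma,e)=\Pi(\sigma,e+1)\boxtimes\sigma,\qquad T_{{\rm std}^\vee}\Pi(\sigma,e)=\Pi(\sigma,e-1)\boxtimes\sigma^\vee .$$
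The representation $\Pi(\sigma,0)$ is supercuspidal, hence generic.

**(I5)** [FS, Chapters VIII and X] The stack $X$ is the quotient by $\mathrm{GL}_n$ of an affine local complete intersection of finite type. In particular $R\Gamma(X,-)$ is exact, and the bundles $V\otimes\mathcal O$ generate $\mathrm{QCoh}(X)$. The stack $X$ is also a component of the derived stack of representations of a finitely generated group $\Omega$, a discretization of a quotient of $W_F$. Restriction to $\Omega$ preserves Ext groups between finite-dimensional representations of that quotient.

The closed points $\varphi$ of $\operatorname{Spec}Z$ are the semisimple parameters. The fibre of $X$ over $\varphi$ has a unique closed point $i:BH\to X$, where $H=\operatorname{Aut}\varphi$.

**(I6)** [HM, §1.2, Step 4] For bounded coherent complexes $\mathcal F,\mathcal G$ on $X$, the complex $\operatorname{Hom}(\mathcal F,\mathcal G)$ is bounded, with finitely generated cohomology over $Z$. This result of [HM] is unconditional.

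From now on "coherent" means bounded coherent. Let $\kappa_\varphi$ be the Koszul complex on generators of the maximal ideal of $\varphi$ in $Z$. By Nakayama's lemma, a complex of $Z$-modules with finitely generated cohomology groups vanishes if its tensor product with every $\kappa_\varphi$ vanishes.

Call $B\in D$ *finite* if it is compact and $\operatorname{Hom}(B',B)$ is finite-dimensional for every compact $B'$. If $B$ is compact, then $\kappa_\varphi*B$ is finite.

### 2.3. Two spectral lemmas

**Lemma 2.1.** *Let $\mathcal G\in\mathrm{QCoh}(X)$ satisfy $i^*\mathcal G=0$. Then $\operatorname{Hom}(\mathcal G,\mathcal F)=0$ for every coherent $\mathcal F$ supported on the fibre over $\varphi$.*

*Proof.* We may assume that $\mathcal F$ is a sheaf. Let $I$ be the ideal of $BH$. By Krull's theorem, the support of $\bigcap I^j\mathcal F$ misses the closed point of the fibre, so it is empty. Each $R\Gamma(V\otimes\mathcal F)$ is finite-dimensional, so $R\Gamma(V\otimes I^j\mathcal F)=0$ for $j\gg0$. Hence $\mathcal F=\lim\mathcal F/I^j\mathcal F$ in $\mathrm{QCoh}(X)$. Each quotient is filtered by sheaves $i_*\rho$ with $\rho\in\operatorname{Rep}H$. ∎

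For $\mathcal F$ of central weight $d_0$ and $d=d_0+nm\ge0$, put
$$\mathrm{Co}_m(\mathcal F)=R\Gamma\big(X,({\rm std}^\vee)^{\otimes d}\otimes{\det}^m\otimes\mathcal F\big).$$
This is a complex of representations of $\Omega\wr S_d$.

**Lemma 2.2.** *For $\mathcal F',\mathcal F$ of central weight $d_0$, the functors $\mathrm{Co}_m$ induce*
$$\operatorname{Hom}(\mathcal F',\mathcal F)=\lim_m\operatorname{Hom}_{\Omega\wr S_d}(\mathrm{Co}_m\mathcal F',\mathrm{Co}_m\mathcal F).$$

*Proof.* Write $C_*$ for group homology. Over $X\times X$, the derived scheme of $\Omega$-homomorphisms $g$ between the two universal representations is $\operatorname{Spec}\operatorname{Sym}C_*(\Omega,{\rm std}^\vee\boxtimes{\rm std})$. The diagonal of $X$ is the open locus $\det g\ne0$. Also $\operatorname{Sym}^dC_*(\Omega,A)=C_*(\Omega\wr S_d,A^{\otimes d})$.

Invert $\det g$ and apply the resulting kernel of the identity functor to $\mathcal F'$. By central weights, we get
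$$\mathcal F'=\operatorname*{colim}_m\ {\det}^{-m}\otimes C_*\big(\Omega\wr S_d,\ {\rm std}^{\otimes d}\otimes\mathrm{Co}_m\mathcal F'\big).$$
The $m$-th term maps to $\mathcal F'$ by the counit for $\mathrm{Co}_m$ and its left adjoint. Now apply $\operatorname{Hom}(-,\mathcal F)$. ∎

## 3. Fourier expansions

The stack of extensions of a line bundle by itself is $[*/F]$. It carries the local system $\psi$. For a point $x$ of the curve, the boundary map $\mathbb G_a=\mathcal O(x)/\mathcal O\to[*/F]$ gives a character sheaf $\psi$ on $\mathbb G_a$.

The corresponding $F$-cover of $\mathbb G_a$ is $H^0(\mathcal O(1))$. Its compactly supported cohomology is one-dimensional, with trivial $F$-action. So $R\Gamma_c(\mathbb G_a,\psi)=0$. This gives the usual vanishing principle.

**(V)** *Suppose an iterated extension of copies of $\mathbb G_a$ acts on a stack. If a sheaf is equivariant against the pullback of $\psi$ from a quotient $\mathbb G_a$, then its compactly supported cohomology vanishes.*

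### 3.1. Fourier inversion

Let $E$ be a family of bundles of degree $\delta$ over some base. Let $\mathcal V$ be the stack of extensions of $E$ by $\mathcal O$, and put $\mathcal V^\vee=H^0(E)$. Pullback of extensions gives a pairing with values in $[*/F]$. Let $\mathrm{FT}:D(\mathcal V)\to D(\mathcal V^\vee)$ and $\mathrm{FT}':D(\mathcal V^\vee)\to D(\mathcal V)$ be the $!$-transforms with kernels $\psi^{-1}[\delta]$ and $\psi[\delta]$.

**Lemma 3.1** (compare [AL2]). *These functors are inverse equivalences up to twist. The isomorphism $\mathrm{FT}\circ\mathrm{FT}'\approx\mathrm{id}$ is restriction to the diagonal of $\mathcal V^\vee$ followed by the trace for $\mathcal V$.*

*Proof.* Let $s$ be a nonzero section over a geometric point. Modifying extensions at a point where $s$ does not vanish gives a homomorphism $\mathbb G_a\to\mathcal V$ on which $s$ induces $\psi$. By (V), the kernel of $\mathrm{FT}\circ\mathrm{FT}'$ is supported on the diagonal. There it is a twist, because $\mathcal V$ is smooth of dimension $\delta$ with homologically trivial fibres. It remains to show that $\mathrm{FT}$ is fully faithful.

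Suppose first that $E$ has positive slopes. A nonsplit extension $\widetilde E$ of $E$ by $\mathcal O$ again has positive slopes. So $R\Gamma_c(H^0(\widetilde E))$ is one-dimensional with trivial $F$-action, and its $\psi$-part vanishes. Thus the kernel of $\mathrm{FT}'\circ\mathrm{FT}$ is also a twist on the diagonal.

In general we may work locally on the base, and choose $0\to E\to E_0\to E_1\to0$ with $E_0,E_1$ of positive slopes. Then $u:\mathcal V_0\to\mathcal V$ is a $\mathcal V_1$-torsor, so $u^*$ is fully faithful. By (V), $\mathrm{FT}_0\circ u^*$ is, up to shift and twist, $\mathrm{FT}$ followed by pushforward along the closed immersion $\mathcal V^\vee\subset\mathcal V_0^\vee$. Hence $\mathrm{FT}$ is fully faithful. ∎

### 3.2. The Bernstein–Zelevinsky filtration

Let $\mathcal P$ be the stack of pairs $(E,s)$, where $E$ has rank $n$ and $s:\mathcal O\to E$ is nonzero over every geometric point of the base. Let $\pi:\mathcal P\to\mathrm{Bun}_n$ be the projection.

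Fix $1\le k\le n$ and $\mathbf d=(0\le d_1\le\dots\le d_k)$. Let $\mathrm{Div}^{\mathbf d}$ classify effective divisors $D_1\le\dots\le D_k$ of these degrees. Let $\mathcal Z_{\mathbf d}$ classify such divisors, a bundle $E$, subbundles $E_1\subset\dots\subset E_k\subset E$, and isomorphisms $E_j/E_{j-1}\cong\mathcal O(D_j)$. There are maps
$$\mathcal P\xleftarrow{\ \mathsf p\ }\mathcal Z_{\mathbf d}\xrightarrow{\ \mathsf q\ }\mathrm{Div}^{\mathbf d}\times\mathrm{Bun}_{n-k}.$$
The map $\mathsf q$ is smooth; call its dimension $\delta$.

Pulling back $E_{j+1}/E_{j-1}$ along $\mathcal O(D_j)\to\mathcal O(D_{j+1})$ gives a point of $[*/F]$. The sum over $j<k$ defines a local system $\psi$ on $\mathcal Z_{\mathbf d}$. Put
$$\alpha_{\mathbf d}(S)=\mathsf p_!(\mathsf q^*S\otimes\psi)[\delta],\qquad\beta_{\mathbf d}(N)=\mathsf q_!(\mathsf p^*N\otimes\psi^{-1})[\delta].$$
Call $\mathbf d$ *degenerate* if $k<n$.

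**Lemma 3.2.**

(a) *Every $N\in D(\mathcal P)$ supported over a quasicompact open of $\mathrm{Bun}_n$ has a filtration with graded pieces $\approx\alpha_{\mathbf d}\beta_{\mathbf d}N$.*

(b) *We have $\beta_{\mathbf d'}\alpha_{\mathbf d}=0$ for $\mathbf d'\neq\mathbf d$. Restriction to the diagonal of $\mathcal Z_{\mathbf d}\times_{\mathcal P}\mathcal Z_{\mathbf d}$, followed by the trace for $\mathsf q$, gives $\beta_{\mathbf d}\alpha_{\mathbf d}\approx\mathrm{id}$.*

*Proof.* We use induction on $n$, allowing an auxiliary base. The case $n=1$ is trivial.

Stratify $\mathcal P$ by the degree $d_1$ of the zero divisor $D_1$ of $s$. A stratum is the stack of extensions of $E'\in\mathrm{Bun}_{n-1}$ by $\mathcal O(D_1)$. Its Fourier dual is $H^0(E'(-D_1))$. This is the union of the zero section and an open part $\mathrm{Div}^{d_1}\times\mathcal P_{n-1}$.

Under Lemma 3.1, the functors for $k=1$ become pushforward from the zero section and restriction to it. For $k>1$ they become the functors for $(d_2-d_1,\dots,d_k-d_1)$ on the open part. Both assertions follow by excision and induction. The filtration is finite, because a given bundle has only finitely many quotient bundles of a given degree, up to isomorphism, and $d_1$ is bounded. ∎

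### 3.3. The Casselman–Shalika formula

Consider the lattices $L_\lambda=\bigoplus t^{-\lambda_j}B_{\rm dR}^+e_j$ in the affine Grassmannian $\mathrm{Gr}$. Call $\lambda$ *dominant* if $\lambda_1\le\dots\le\lambda_n$. Put $h(\lambda)=\sum_{j<j'}(\lambda_{j'}-\lambda_j)$. Let $V_\lambda$ be the irreducible representation with extreme weight $\lambda$.

Let $J$ be the group of automorphisms of the lattice with basis $f_j=t^{j-1}e_j$ that are upper unitriangular modulo $t$. Let $\mathsf H$ be either $J$ or the loop group $LU$. In both cases $g\mapsto\sum g_{j,j+1}\bmod B^+_{\rm dR}$, with entries taken in the basis $(e_j)$, is a homomorphism. It defines a character sheaf $\psi$ on $\mathsf H$.

The $\mathsf H$-orbits on $\mathrm{Gr}$ are the $\mathsf HL_\lambda$. The stabilizer of $L_\lambda$ is cut out by $g_{jj'}\in t^{\lambda_{j'}-\lambda_j}B^+_{\rm dR}$. So $\psi$ is trivial on it exactly when $\lambda$ is dominant, and in that case its image in $\mathrm{GL}(L_\lambda/t)$ is $U$. For dominant $\lambda$, let $\Delta_\lambda$ be the extension by zero of $\psi[h(\lambda)]$ from $\mathsf HL_\lambda$.

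**Lemma 3.3.** *For both choices of $\mathsf H$, we have $\Delta_0*\mathcal S_{V_\lambda}\cong\Delta_\lambda$. For $LU$ this also holds, up to twist, as the leg moves.*

*Proof.* Equivariant sheaves vanish on nondominant orbits. Let $\mu$ be dominant. The stalk of $\Delta_\lambda*\mathcal S_{\wedge^r}$ at $L_\mu$ is an integral over the subspaces of codimension $r$ in $L_\mu/t$.

The $U$-orbit of $L_{\mu-e_I}$, for $|I|=r$, lies in $\mathsf HL_{\mu-e_I}$, and $\psi$ is trivial on it. It is an affine space of dimension $u(I)=\#\{j<j':j\in I,\ j'\notin I\}$. We have $r(n-r)-2u(I)=h(e_I)$. Hence $\Delta_\lambda*\mathcal S_{\wedge^r}$ is filtered by the $\Delta_{\lambda+e_I}$ with $\lambda+e_I$ dominant, each occurring once.

This is Pieri's rule, so $\Delta_0*\mathcal S_{V_\lambda}$ and $\Delta_\lambda$ have the same stalkwise Euler characteristics. Also $V_\lambda$ is a summand of a tensor product of exterior powers and powers of $\det^{-1}$. So the stalk of $\Delta_0*\mathcal S_{V_\lambda}$ at $L_\mu$ lies in the single degree $-h(\mu)$. The lemma follows. ∎

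Let $\mathcal Q_r$ classify a flagged trivial bundle $E_0\in[*/U(F)]$, legs $x_1,\dots,x_r$, and a modification $E_0\subset E$ at the legs. The section $e_1$ gives a map $\mathcal Q_r\to\mathcal P\times(\mathrm{Div}^1)^r$. For a polynomial representation $V$ of $\mathrm{GL}_n^r$, let $\mathcal W_V^{\pm}$ be the $!$-pushforward of $\psi^{\pm1}\otimes\mathcal S_V$. By base change,
$$\pi_!\mathcal W_V^+=T_VW,\qquad \mathrm{pr}_!(\mathcal W_V^-\otimes\pi^*B)=\mathrm{Wh}(T_{V^\vee}B). \tag{2}$$

Let $\lambda=(\lambda^1,\dots,\lambda^r)$ be dominant weights with nonnegative entries, and put $V_\lambda=\boxtimes_u V_{\lambda^u}$. Let $\mathrm{Conf}_r\subset(\mathrm{Div}^1)^r$ be the locus of distinct legs. The formula $D_j=\sum_u\lambda^u_jx_u$ defines a map $\iota_\lambda:\mathrm{Conf}_r\to\mathrm{Div}^{\mathbf d}$, with $\mathbf d$ nondegenerate. Taking all $\lambda^u\ne0$, these maps give finite étale covers of the strata of a finite stratification of $\mathrm{Div}^{\mathbf d}$, and then $r\le d_n$.

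**Corollary 3.4.** *Over $\mathrm{Conf}_r$,*
$$\mathrm{pr}_!(\mathcal W^+_{V_\lambda}\otimes A)\approx\alpha_{\mathbf d}(\iota_{\lambda!}A),\qquad\mathrm{pr}_!(\mathcal W^-_{V_\lambda}\otimes N)\approx\iota_\lambda^*\beta_{\mathbf d}N.$$

*Proof.* The flag of $E_0$ induces a flag of $E$. Stratify $\mathcal Q_r$ by the divisors of its graded pieces, and integrate first over $E_0$, keeping the flagged bundle $E$ fixed. The result is the product, over the legs, of the corresponding stalks of $\Delta_0*\mathcal S_{V_{\lambda^u}}$ for $LU$.

By Lemma 3.3 only the stratum $\lambda$ contributes. This stratum is open in the support of $\mathcal S_{V_\lambda}$. On it the flagged bundle $E$ determines $E_0$, so it is the pullback of $\mathcal Z_{\mathbf d}$ along $\iota_\lambda$. ∎

## 4. Hecke operators on Eisenstein series

We need a standard filtration (compare [BG]), in a form that is functorial in the kernel.

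Let $P$ be the standard parabolic of type $(n_1,\dots,n_r)$, with Levi $M$. Consider the local stack classifying a $P$-bundle on the formal neighbourhood of the legs and a modification of its underlying vector bundle. A sheaf $\mathcal K$ with bounded support on this stack defines a functor $\mathrm{Eis}_{\mathcal K}$. It pulls back as for $\mathrm{Eis}_P$, tensors with $\mathcal K$, and pushes forward to the modified bundle. The unit kernel gives $\mathrm{Eis}_P$, and $T_{\mathcal S}\mathrm{Eis}_{\mathcal K}=\mathrm{Eis}_{\mathcal K*\mathcal S}$.

The modified bundle inherits a $P$-structure. Stratify by the change $\mu\in\mathbb Z^r$ in the degrees of the graded pieces. Degrees of saturations are upper semicontinuous, so the locus $\{\mu_1\le0\}$ is open. Let $\mathrm{CT}_\mu\mathcal K$ be the normalized $!$-pushforward from the stratum $\mu$ to the local Hecke stack of $M$.

**Lemma 4.1.**

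(a) *$\mathrm{Eis}_{\mathcal K}(S)$ has a filtration, functorial in $\mathcal K$, with graded pieces $\mathrm{Eis}_P(T_{\mathrm{CT}_\mu\mathcal K}S)$.*

(b) *$\mathrm{CT}_\mu(\mathcal K*\mathcal S)$ is filtered by the $\mathrm{CT}_\nu\mathcal K*\mathrm{CT}_{\mu-\nu}\mathcal S$.*

(c) *$T_V\mathrm{Eis}_P(S)$ is filtered by the $\mathrm{Eis}_P(T_{V_\mu}S)$, where $V_\mu$ is the $\mu$-weight space for $Z(\widehat M)$. This holds for any number of legs, compatibly with the Weil group actions.*

*Proof.* On a stratum, the modification is a modification of $P$-bundles. So (a) and (b) follow from excision, base change and the projection formula. For (c), use $\mathrm{CT}_\mu\mathcal S_V=\mathcal S_{V_\mu}$. The Tate twists that arise are linear in $\mu$, and are absorbed by the unramified twist in the normalization of $\mathrm{Eis}_P$. ∎

In particular, $\mathrm{Eis}_P$ is compatible with excursion operators.

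## 5. The Rankin–Selberg argument

Theorem A for $n=1$ is a case of [Z1]. **From now on $n\geq2$, and we assume Theorem A in all smaller ranks.**

**Proposition 5.1.** *For finite $B',B\in D$, the map $\operatorname{Hom}(B',B)\to\operatorname{Hom}(cB',cB)$ is an isomorphism.*

### 5.1. The nondegenerate part

Fix $d\ge1$. Put $Y=(\mathrm{Div}^1)^d$ and $Y^\circ=\mathrm{Conf}_d$. Let $\mathcal W^\pm$ be the sheaves attached to ${\rm std}^{\boxtimes d}$. They are $S_d$-equivariant. Define functors between $D(Y)^{S_d}$ and sheaves on the degree $d$ part of $\mathcal P$ by
$$\Phi(A)=\mathrm{pr}_!(\mathcal W^+\otimes A)_{S_d},\qquad\Psi(N)=\mathrm{pr}_!(\mathcal W^-\otimes N).$$

Stratify $Y$ by coincidences among the legs. On the stratum of a point $y$, fusion and Schur–Weyl duality give
$$\mathcal W^\pm=\bigoplus_\lambda\mathcal W^\pm_{V_\lambda}\otimes\Sigma_\lambda ,$$
where the $\Sigma_\lambda$ are distinct irreducible representations of the stabilizer $S_y$. Corollary 3.4 and Lemma 3.2(b) give two facts:
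$$\beta_{\mathbf d}\Phi=0\ \text{ for degenerate }\mathbf d;\qquad\Psi N=0\iff\beta_{\mathbf d}N=0\ \text{ for all nondegenerate }\mathbf d. \tag{3}$$

**Lemma 5.2.** *If $A=\Psi N$, or a twist of it, then $\Psi\Phi A\approx A$ as sheaves on $Y$.*

*Proof.* Identify $S_d$-coinvariants with invariants. Then $\Psi\Phi A$ is a summand of an integral over $\mathcal Q_d\times_{\mathcal P}\mathcal Q_d$. Restrict to the diagonal, where $\psi$ and $\psi^{-1}$ cancel. Then apply the Verdier self-duality of the Satake sheaf and the trace. Up to twist, this gives a map $\Psi\Phi A\to A$.

We check that it is an isomorphism at $y$. By Corollary 3.4 and Lemma 3.2(b), the stalk of the source is
$$\bigoplus_\lambda\Sigma_\lambda\otimes(\Sigma_\lambda\otimes A_y)^{S_y}.$$
Each $\mathcal W^\pm_{V_\lambda}$ comes from the open stratum described in Corollary 3.4. There our map is the isomorphism of Lemma 3.2(b), tensored with a nondegenerate pairing on $\Sigma_\lambda$. So it identifies the source with the sum of the $\Sigma_\lambda$-isotypic parts of $A_y$. For $A=\Psi N$ that sum is all of $A_y$. ∎

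Let $\Phi^R$ be the right adjoint of $\Phi$.

**Lemma 5.3.** *There are a twist $\chi_0$ on $Y$ and an $S_d$-equivariant natural transformation $\gamma:\chi_0\otimes\Psi\to\Phi^R$ that is an isomorphism over $Y^\circ$.*

*Proof.* Let $\widetilde{\mathcal Q}$ classify $(E_0,s)\in[*/\mathrm{Mir}]\subset\mathcal P$ and a chain $E_0\subset\dots\subset E_d$ with quotients of length one. Let
$$g:\widetilde{\mathcal Q}\to[*/\mathrm{Mir}]\times Y,\qquad f:\widetilde{\mathcal Q}\to\mathcal P$$
be the projections, where $f$ records $(E_d,s)$. The map $g$ is proper. Put $v=(n-1)d$. Before taking coinvariants, $\Phi$ is $A\mapsto f_!g^*(\tau\boxtimes A)[v]$, up to twist. By (I2),
$$\Psi\approx\mathrm{Wh}\,g_*f^*[v],\qquad\Phi^R\approx\mathrm{Wh}\,g_*f^![-v].$$
So we need a map $f^*[2v]\to f^!$, up to twist, that is invertible over $Y^\circ$. We construct it one modification at a time.

Let $\mathcal T^+\to\mathcal P$ classify a point $y$ and a subsheaf $E'\subset E$ of colength one at $y$. This map is smooth of dimension $n$. The locus $\mathcal T$ where $s\in E'$ is the zero locus of a section of a line bundle. Its Gysin class gives a map $\theta^*[2n-2]\to\theta^!$, up to twist, for $\theta:\mathcal T\to\mathcal P$.

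Let $\mathcal T^\circ\subset\mathcal T$ be the open locus where $s$, as a section of $E'$, does not vanish at $y$. We claim that on $\mathcal T^\circ$ the map $\theta$ is smooth and the Gysin map is invertible.

Work locally on $\mathcal P$ and choose $l\gg0$. Consider pairs $(y,\xi)$, where $\xi:E\to\mathcal O(l)$ satisfies $\xi|_y\ne0$ and $\xi(s)\neq0$. They map smoothly to $\mathcal T^+$ by $E'=\ker(\xi|_y)$. The preimage of $\mathcal T$ is the locus where $\xi(s)$ vanishes at $y$. The part where this zero is simple surjects onto $\mathcal T^\circ$, because the first-order jet of $\xi$ at $y$ can be prescribed.

After the v-cover that orders the zeros of $\xi(s)$, the locus of simple zeros is locally a pullback of the diagonal of $\mathrm{Div}^1\times\mathrm{Div}^1$. So it is étale over the smooth space of maps $\xi$. This proves that $\theta$ is smooth on $\mathcal T^\circ$.

The same description shows that the Gysin map is pulled back from that of the diagonal. The latter is defined over $\overline{\mathbb F}_q$, where $\mathrm{Div}^1$ has a single point. So it is invertible everywhere or nowhere. It is invertible where $s|_y\ne0$ in $E$, since there $\mathcal T$ is a hyperplane in a $\mathbb P^{n-1}$-bundle. This proves the claim.

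Over $Y^\circ$ every step of the chain lies in $\mathcal T^\circ$, because $s$ vanishes nowhere in $E_0$. So the composite of the $d$ Gysin maps is invertible there. Over $Y^\circ$ this composite is a product of $d$ classes of even degree, which $S_d$ permutes. Averaging over $S_d$ therefore gives an equivariant transformation with the same restriction to $Y^\circ$. ∎

**Lemma 5.4.** *Suppose $\Psi N$ is lisse of finite rank. Put $A=\chi_0\otimes\Psi N$, and let $\varepsilon:\Phi A\to N$ be adjoint to $\gamma$. Then $\Psi(\varepsilon)$ is an isomorphism.*

*Proof.* The composite $A\to\Phi^R\Phi A\to\Phi^RN$ is $\gamma$. Hence $\Phi^R(\varepsilon)$ is split surjective over $Y^\circ$. By Lemma 5.3, so is $\Psi(\varepsilon)$. By Lemma 5.2, its source and target are lisse of the same finite rank in each degree. So it is invertible over $Y^\circ$, and, being a map of lisse objects, everywhere. ∎

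### 5.2. The degenerate part is negligible

We may assume that $B'$ and $B$ lie in one degree $d_0$. Put $B_m=T_{\det}^mB$, define $B'_m$ likewise, and put $d=d_0+nm$.

For $m\gg0$, the sheaf $B'_m$ is supported on bundles with positive slopes. Over that open locus $\pi$ is smooth of dimension $d$. Let $N\approx\pi^*B'_m[2d]$ be the extension by zero of $\pi^!B_m'$ from that locus. By (2), Lemma 5.4 applies to $N$. We obtain maps
$$\pi_!\Phi A\xrightarrow{\ \pi_!\varepsilon\ }\pi_!N\longrightarrow B'_m. \tag{4}$$

**Lemma 5.5.** *Let $K_m$ be the cone of the composite (4). There is a constant $C$ such that $\operatorname{Hom}(K_m,B_m)$ lies in degrees $\ge 2m-C$ for all large $m$.*

*Proof.* In this proof $C$ denotes constants independent of $m$ and $\mathbf d$.

Apply excision to the zero section of $H^0(E)$. It shows that the cone of the second map in (4) is a fixed twist of $B'_m[2d]$. By (I1), this cone contributes in degrees $\ge2d-C$.

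By (3) and Lemmas 3.2 and 5.4, the cone of $\varepsilon$ is filtered by pieces $\approx\alpha_{\mathbf d}\beta_{\mathbf d}N$ with $\mathbf d$ degenerate. Fix such a $\mathbf d$, of length $k<n$. Put $e=\sum d_j$, and let $P$ have type $(k,n-k)$. Let $\Theta_{\mathbf d}$ be the functor $\pi_!\alpha_{\mathbf d}\beta_{\mathbf d}\pi^*$ *in rank $k$*, acting on the first factor of $\mathrm{Bun}_k\times\mathrm{Bun}_{n-k}$. The stack $\mathcal Z_{\mathbf d}$ is the pullback of its rank $k$ analogue to $\mathrm{Bun}_P$. Therefore
$$\operatorname{Hom}(\pi_!\alpha_{\mathbf d}\beta_{\mathbf d}N,B_m)\approx\operatorname{Hom}\big(\Theta_{\mathbf d}(\mathrm{CT}_{P!}B'_m)_e,\ (\mathrm{CT}_{P*}B_m)_e\big)[-2d]. \tag{5}$$

By (1), this vanishes unless $e-km$ lies in a fixed finite set. For those values, (I3) shows that the two constant terms are obtained by applying $T_{\det}^m$ to finitely many fixed compact objects. By Künneth, it suffices to bound (5) when these are exterior products.

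So let $S$ be compact on $\mathrm{Bun}_k$. By (2) and Corollary 3.4, the object $\Theta_{\mathbf d}T^m_{\det}S$ is filtered by retracts of objects
$$R\Gamma_c\big(\mathrm{Conf}_r,\ T_VW\otimes\mathrm{Wh}(T_{V^\vee}T_{\det}^mS)\big),\qquad r\le d_k,$$
with the integrand possibly twisted. The integrand is lisse on all of $(\mathrm{Div}^1)^r$. By induction $cS$ is bounded. Hence the Whittaker factor lies in degrees $\le C$, uniformly in $V$ and $m$.

Weil–Deligne cohomology has amplitude $[0,2]$. By excision and induction on $r$, the functor $R\Gamma_c(\mathrm{Conf}_r,-)$ raises degrees by at most $2r$ on such integrands. Therefore
$$\Theta_{\mathbf d}T^m_{\det}S\in a\big(\mathrm{QCoh}^{\le2d_k+C}(\mathrm{Par}_k)\big).$$

The rank $k$ factor of the target in (5) has image under $c$ that is bounded uniformly in $m$, again by induction. The rank $n-k$ factors contribute a fixed bounded complex. So (5) lies in degrees $\ge2d-2d_k-C$. Finally $d_k\le e\le km+C$, and so $2d-2d_k\ge2(n-k)m-C$. ∎

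### 5.3. Proof of Proposition 5.1

Put $\mathrm{Co}(B_m)=\mathrm{Wh}(T_{({\rm std}^\vee)^{\boxtimes d}}B_m)$. This is an $S_d$-equivariant lisse object of finite rank on $Y$. By the construction of the spectral action, its restriction to $\Omega\wr S_d$ is $\mathrm{Co}_m(cB)$.

By (2) and (I2), the right adjoint of $\pi_!\Phi$ is given on $D$ by $\omega_Y\otimes\mathrm{Co}$. So the map induced by (4) factors as
$$\operatorname{Hom}(B',B)\to\operatorname{Hom}(\mathrm{Co}\,B'_m,\mathrm{Co}\,B_m)\to\operatorname{Hom}(A,\omega_Y\otimes\mathrm{Co}\,B_m). \tag{6}$$
By Lemma 5.5, the composite is bijective on $H^j$ for $j<2m-C$.

By construction, $A\cong\chi\otimes\omega_Y\otimes\mathrm{Co}\,B'_m$. Here $\chi$ is a character of $W_F\wr S_d$ that does not depend on $B'$ and is a power of $|\cdot|$ on each factor $W_F$.

We claim that $\chi=1$ for large $m$. Apply the above to $B'=B=\Pi(\sigma,d_0)$, with $\sigma$ irreducible of dimension $n$. Then $\mathrm{Co}\,B_m=(\sigma^\vee)^{\boxtimes d}$, and the last term of (6) has nonzero $H^0$. A nontrivial power of $|\cdot|$ cannot fix $\sigma$. Schur's lemma then gives $\chi=1$.

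Return to general $B',B$. The last two terms of (6) are now abstractly isomorphic, and they have finite-dimensional cohomology. Hence the first map of (6) is bijective on $H^j$ for $j<2m-C$. Let $m\to\infty$ and apply (I5) and Lemma 2.2. ∎

## 6. The functor $a$ is fully faithful

Fix a closed point $\varphi=\sigma_1\oplus\dots\oplus\sigma_r$ of $\operatorname{Spec}Z$, with $\sigma_j$ irreducible of dimension $n_j$. Let $P$ have type $(n_1,\dots,n_r)$, and write $\kappa=\kappa_\varphi$.

**Lemma 6.1.** *There are a finite object $B$ and a perfect complex $\mathcal E$ supported on the closed point $BH$ such that $\mathcal E*B\ne0$.*

*Proof.* Choose generators $\xi_1,\dots,\xi_u$ of the two-sided ideal $\ker(\Lambda[\Omega]\to\operatorname{End}_\Lambda\varphi)$. Their matrix entries define a map
$$V\otimes\mathcal O\to\mathcal O,\qquad V=({\rm std}\otimes{\rm std}^\vee)^{\oplus u}.$$
Let $\kappa'$ be its Koszul complex. A representation killed by all the $\xi_j$ is semisimple. So $\mathcal E=\kappa\otimes\kappa'$ is supported on $BH$.

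Let $S=\boxtimes_j\Pi(\sigma_j,e_j)$, where the slopes $e_j/n_j$ decrease with large gaps. Then $B=\mathrm{Eis}_P(S)$ is, up to shift, an irreducible representation on a single stratum $b$. It is finite, and has parameter $\varphi$.

Apply Lemma 4.1(c) to the finitely many representations $\wedge^jV$. By (I4), the graded piece of weight $\mu$ is the Eisenstein series of a sum of copies of $\boxtimes_j\Pi(\sigma_j,e_j+\mu_j)$. Since the gaps are large, it is supported on a single stratum, which equals $b$ only for $\mu=0$. So all the stalks $i_b^*T_{\wedge^jV}B$ lie in one common cohomological degree.

As a representation of $\Omega^2$,
$$i_b^*T_{{\rm std}\boxtimes{\rm std}^\vee}B=\bigoplus_j(\sigma_j\boxtimes\sigma_j^\vee)\otimes i_b^*B .$$
Each $\xi_j\otimes1$ acts on this by zero. So the last differential of $i_b^*(\kappa'*B)$ vanishes, and its top cohomology is nonzero. The maximal ideal of $\varphi$ acts nilpotently on $\kappa'*B$, so $\mathcal E*B\ne0$. ∎

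**Theorem 6.2.** *The unit $\mathcal O\to cW$ is an isomorphism. Hence $a$ is fully faithful.*

*Proof.* Let $\mathcal N$ be the cone of the unit. Apply Proposition 5.1 with $B'=(\kappa\otimes V)*W$. For all finite $B$ and all $V$, it gives
$$\operatorname{Hom}(\kappa\otimes V\otimes\mathcal N,cB)=0. \tag{7}$$

For $\mathcal G\in\mathrm{QCoh}(X)$, define $\mathcal G^*$ by $\operatorname{Hom}(-,\mathcal G^*)=R\Gamma(-\otimes\mathcal G)^\vee$. If every $R\Gamma(V\otimes\mathcal G)$ is finite-dimensional, then $\mathcal G=\mathcal G^{**}$. This applies to $\mathcal G=cB$. So (7) says that
$$\kappa\otimes\mathcal N\otimes(cB)^*=0 .$$

Take $B$ and $\mathcal E$ from Lemma 6.1. By Proposition 5.1, $\mathcal E\otimes cB=c(\mathcal E*B)$ is nonzero. Hence $\mathcal E^\vee\otimes(cB)^*\ne0$. The complex $\mathcal E^\vee$ is filtered by shifts of sheaves $i_*\rho$, so $i^*((cB)^*)\ne0$. A tensor product of nonzero complexes of vector spaces is nonzero. It follows that $i^*(\kappa\otimes\mathcal N)=0$.

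Lemma 2.1 now gives $\operatorname{Hom}(\kappa\otimes\mathcal N,\kappa)=0$. Equation (7) with $B=\kappa*W$ gives $\operatorname{Hom}(\kappa\otimes\mathcal N,\kappa\otimes cW)=0$. Therefore $\kappa\otimes\mathcal N$ has no nonzero endomorphisms, so it vanishes.

This holds for every $\varphi$. By (I1), each $R\Gamma(V\otimes\mathcal N)$ has finitely generated cohomology over $Z$. So $\mathcal N=0$ by Nakayama's lemma. Finally, linearity gives $ca(\mathcal F)=\mathcal F\otimes cW=\mathcal F$. ∎

It follows that the essential image of $a$ is the left orthogonal of $\ker c$. Also, if $a(\mathcal F)$ is compact, then $\mathcal F$ is compact, hence perfect.

## 7. Coherence

Let $\mathcal H$ be the thick subcategory generated by the Satake sheaves on the local Hecke stack at $\infty$. It is a rigid monoidal category with a bounded perverse $t$-structure. Its action on $D$ preserves compact objects and $\ker c$.

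The local Hecke stack classifies pairs of lattices. Let $\eta$ be the map $L\mapsto(L,L_0)$ from $\mathrm{Gr}$ to this stack. Take $\Delta_0$ for the group $J$. It has bounded support. Put
$$\mathcal L=\eta_\natural\Delta_0,$$
where $\eta_\natural$ is left adjoint to $\eta^*$. On a bounded part we may replace $L^+\mathrm{GL}_n$ by a finite-dimensional quotient, and then $\eta_\natural$ is a shift of $\eta_!$.

**Lemma 7.1.** *We have $\mathcal L\in\mathcal H$. There is a triangle $\mathcal L\to\mathbf 1\to\mathcal C$ in which $\mathcal C$ is filtered by objects $\mathcal S_V[j]$ with $j\ge1$.*

*Proof.* By the self-duality of $\mathcal S_V$ and Lemma 3.3,
$$\operatorname{Hom}(\mathcal L,\mathcal S_V)=\big((\Delta_0*\mathcal S_V)_{L_0}\big)^\vee .$$
For irreducible $V$, this is $\Lambda$ in degree zero if $V$ is trivial, and zero otherwise.

So $\operatorname{Hom}(\mathcal L,\mathcal S)$ is finite-dimensional for all $\mathcal S\in\mathcal H$. The category $\mathcal H$ contains the $*$-extensions of constant sheaves from the Schubert strata. Each stratum is the classifying stack of a connected group, so $\mathcal H$ also contains the $*$-pushforward of $\Lambda$ from a point of the stratum. Hence $\mathcal L$ has finite-dimensional stalks. Since its support is bounded, it lies in $\mathcal H$.

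Choose a nonzero map $\mathcal L\to\mathbf 1$, with cone $\mathcal C$. The long exact sequence gives $H^j\operatorname{Hom}(\mathcal C,\mathcal S_V)=0$ for all $j\le0$ and all $V$. So $\mathcal C$ lies in perverse degrees $\le-1$. ∎

**Proposition 7.2.** *If $cK=0$, then $T_{\mathcal L}K=0$.*

*Proof.* By (I2), (2) and (3),
$$\beta_{\mathbf d}\,\pi^*T^m_{\det}K=0\quad\text{for all nondegenerate }\mathbf d\text{ and all }m\in\mathbb Z. \tag{8}$$

Let $E^\flat$ be a bundle with a basis $f=(f_j)$ of its fibre at $\infty$. Lift $f$ to the completion at $\infty$, and put $e_j=t^{1-j}f_j$. Each lattice $L\in JL_0$ then defines a modification $E_L$ of $E^\flat$. The formula
$$\mathcal A(E^\flat,f)=R\Gamma_c\big(JL_0,\ K(E_L)\otimes\psi\big)$$
defines a sheaf on the stack of pairs $(E^\flat,f)$. Indeed, two lifts of $f$ differ by an element of $J$ in the kernel of its character. The sheaf $\mathcal A$ is equivariant, against a nondegenerate character, for the action of $U$ on $f$.

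The stalks of $T_{\mathcal L}K$ are integrals of stalks of $\mathcal A$. So it suffices to show that $\mathcal A=0$.

Suppose that $\mathcal A$ has a nonzero geometric stalk at $(E^\flat,f)$. Choose a line subbundle $\mathcal M_1\subset E^\flat$ whose fibre at $\infty$ is spanned by $f_1$. We construct line bundles $\mathcal M_2,\dots,\mathcal M_n$ and maps $s_j:\mathcal M_j(-\infty)\to\mathcal M_{j+1}$, enlarging the geometric point as needed.

At stage $j$ we have a quotient $E'$ of rank $n-j$, with basis $f_{j+1},\dots,f_n$ at $\infty$. We also have a nonzero sheaf on the stack of extensions of $E'$ by $\mathcal M_j$ equipped with lifts of this basis. For $j=1$ this sheaf is the restriction of $\mathcal A$.

That stack is the stack of extensions of $E'$ by $\mathcal M_j(-\infty)$. By Lemma 3.1, the Fourier transform has a nonzero stalk at some $s_j:\mathcal M_j(-\infty)\to E'$. The $j$-th row of $U$ acts by translations, so (V) forces $s_j(tf_j)=\pm f_{j+1}$ at $\infty$. In particular $s_j\ne0$.

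Let $\mathcal M_{j+1}$ be the saturation of the image of $s_j$. Now let $E'$ and its basis vary among the extensions of $E'/\mathcal M_{j+1}$ by $\mathcal M_{j+1}$. The Fourier coefficient at $s_j$ gives the nonzero sheaf for the next stage.

At the end, the integral of $\mathcal A\otimes\psi^{-1}$ over all flagged pairs $(E^\flat,f)$ with graded pieces $\mathcal M_j$ is nonzero. Since $JL_0=(J\cap LU)L_0$, this is an integral over triples $(E^\flat,f,E)$. Here $E$ is flagged, with graded pieces $\mathcal M_j((j-1)\infty)$, and the $s_j$ are nonzero maps between consecutive pieces.

The flagged bundle $E$ determines $E^\flat$, which equals $\sum_j t^{j-1}E_j$ near $\infty$. It also determines a preferred basis $f_j=t^{j-1}e_j$, where $(e_j)$ is any local basis of $E$ adapted to the flag and inducing the given generators of the graded pieces. By the choice of the $s_j$, the integrand is independent of $f$. At the preferred basis it is $K(E)\otimes\psi^{-1}$, with $\psi$ as in §3.2.

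After tensoring by $\mathcal M_1^{-1}$, the integral is therefore a shift of a stalk of one of the sheaves in (8). This is a contradiction. ∎

A left or right dual $\mathcal S^\vee$ of $\mathcal S\in\mathcal H$ is a retract of $\mathcal S^\vee*\mathcal S*\mathcal S^\vee$. So every iterated dual of $\mathcal L$ also annihilates $\ker c$. By adjunction we get:

**Corollary 7.3.** *Let $\mathcal S$ be $\mathcal L$ or an iterated dual of it. Then $T_{\mathcal S}$ annihilates $\ker c$ and takes values in the image of $a$. If $B$ is compact, then $cT_{\mathcal S}B$ is perfect.* ∎

**Theorem 7.4.** *The functor $c$ sends compact objects to coherent complexes, and it is fully faithful on compact objects.*

*Proof.* By Theorem 6.2 and the exactness of $R\Gamma(X,-)$, there are no positive Ext groups between the objects $T_VW$. By Lemma 7.1, the map $T_VW\to T_{\mathcal C}T_VW$ is therefore zero. By naturality, every map $T_VW\to B[j]$ lifts to $T_{\mathcal L}B[j]$.

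Thus $cT_{\mathcal L}B\to cB$ is surjective on all cohomology sheaves. If $B$ is compact, the source is perfect, so $cB$ is coherent.

For compact $B',B$, the cone of $\operatorname{Hom}(B',B)\to\operatorname{Hom}(cB',cB)$ now has finitely generated cohomology groups over $Z$. By Proposition 5.1, its tensor product with $\kappa_\varphi^\vee\otimes\kappa_\varphi$ vanishes for every $\varphi$. So the cone is zero. ∎

## 8. Essential surjectivity

The image $\mathcal I=c(D^\omega)$ is a thick subcategory of the coherent complexes. It is stable under tensor product with perfect complexes.

Let $R$ be the right adjoint of $c$. Since $a$ is fully faithful, $cR=\mathrm{id}$. By Theorem 7.4, $RcB=B$ for compact $B$. We must show that $R\mathcal F$ is compact for every coherent $\mathcal F$.

### 8.1. Skyscrapers

**Lemma 8.1.** *For every closed point $i:BH\to X$ and every $\rho\in\operatorname{Rep}H$, the sheaf $i_*\rho$ lies in $\mathcal I$.*

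*Proof.* We use the standard local model at $\varphi$. Let $\mathfrak h=\operatorname{Lie}H$, and let $\mathfrak q$ be the space of monodromy operators $N$ compatible with $\varphi$. Put
$$\operatorname{Spec}\mathcal R=\{(x,N)\in\mathfrak h\times\mathfrak q:[x,N]=0\}.$$
Near the origin, send $(x,N)$ to the Weil–Deligne representation obtained from $(\varphi,N)$ by multiplying Frobenius by $1+x$. This map to $X$ is étale at the origin of $[\operatorname{Spec}\mathcal R/H]$ and preserves the stabilizer. By Luna's fundamental lemma, coherent complexes on $X$ supported over $\varphi$ are the same as $H$-equivariant coherent complexes over $\mathcal R$ supported where $x$ is nilpotent.

*Weights.* Choose a homomorphism $w:\Lambda^\times\to\mathbb Q$ with $w(q)=\pm1$. The Frobenius eigenvalues on $\sigma_j$ differ by roots of unity, so they have a common weight $w_j$. Order the $\sigma_j$ so that $w_1\le\dots\le w_r$.

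The $w_j$ define a rational central cocharacter of $H$. It grades all $H$-modules. Choose the sign of $w$ so that the linear functions on $\mathfrak q$ have weight $1$. Then $\mathcal R$ has weights $\ge0$, and $\mathcal R_0=\Lambda[\mathfrak h]$. For $\mathcal F$ supported over $\varphi$, the decomposition of $V\otimes\mathcal F$ by the weights of Frobenius eigenvalues is induced by this grading of $V|_H$.

*A test object.* Put $S=\boxtimes_j\Pi(\sigma_j,0)$ and $B=\mathrm{Eis}_P(S)$. This is a nonzero parabolic induction on the open stratum of trivial bundles. Let $\mathcal F=cB$. It is nonzero and supported over $\varphi$.

In the filtration of $T_VB$ from Lemma 4.1(c), the piece $\mu$ has Frobenius weight $\sum w_j\mu_j$. It receives no maps from $B$ unless the trivial bundle has a $P$-reduction of degree $\mu$. That requires $\mu_1+\dots+\mu_j\le0$ for all $j$, with equality for $j=r$. These conditions imply $\sum w_j\mu_j\ge0$. Hence
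$$\operatorname{Hom}(\mathcal F,\rho\otimes\mathcal F)=0\quad\text{whenever }\rho\text{ has negative weight}. \tag{9}$$

*The object has a single weight.* By (9), the tautological map $N:\mathcal F\to\mathfrak q\otimes\mathcal F$ is zero. So the cohomology of $\mathcal F$ is finitely generated over $\mathcal R_0$. It therefore has a lowest weight $u$ and a highest weight $v$.

A complex with weights $>u$ has a free resolution with weights $>u$. So it has no maps to a complex with weights $\le u$. For $\rho$ of weight $u-v$, this gives
$$\operatorname{Hom}(\mathcal F,\rho\otimes\mathcal F)=\operatorname{Hom}_{\mathcal R_0}(\mathcal F_u,\rho\otimes\mathcal F_v)^H .$$
The complexes $\mathcal F_u$ and $\mathcal F_v$ are nonzero and perfect over $\mathcal R_0$. Their supports are closed invariant subsets of the nilpotent cone, so both contain $0$. Thus the right side is nonzero for some such $\rho$. By (9), $u=v$.

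So $\mathcal F$ is pushed forward from $[\mathfrak h/H]$. Its tensor product with the Koszul complex of $x$ is then the pushforward under $i$ of a nonzero complex of $H$-representations. Every representation of $H$ is a summand of some $V|_H$. It follows that this tensor product lies in $\mathcal I$, and then that every $i_*\rho$ does. ∎

Let $T_{\mathcal L'}$ be the right adjoint of $T_{\mathcal L}$, and $T_{\mathcal L''}$ the right adjoint of $T_{\mathcal L'}$.

**Lemma 8.2.** *If $\mathcal F$ is coherent, then $T_{\mathcal L'}R\mathcal F$ is compact.*

*Proof.* The cone of $a\mathcal F\to R\mathcal F$ lies in $\ker c$. So Corollary 7.3 gives
$$T_{\mathcal L'}R\mathcal F=T_{\mathcal L'}a\mathcal F=a\mathcal F'$$
for some $\mathcal F'$. Since $\mathcal L'\in\mathcal H$, the complex $\mathcal F'$ is filtered by shifts of complexes $V\otimes\mathcal F$. Thus it is coherent. We show that it is perfect.

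By adjunction,
$$\operatorname{Hom}(\mathcal F',i_*\rho)=\operatorname{Hom}(\mathcal F,\ cT_{\mathcal L''}Ri_*\rho).$$
By Lemma 8.1 and Corollary 7.3, the complex $cT_{\mathcal L''}Ri_*\rho$ is perfect. It is filtered by a fixed finite list of shifts of sheaves $V\otimes i_*\rho$. So its cohomological range is bounded independently of $\rho$.

Since $X$ is Gorenstein and $R\Gamma(X,-)$ is exact, the right side is bounded above uniformly in $\rho$. Hence $i^*\mathcal F'$ is bounded. This holds at every closed point of $X$, so $\mathcal F'$ is perfect. ∎

### 8.2. Constant terms of $R\mathcal F$

**Proposition 8.3.** *Let $\mathcal F$ be coherent, and let $P$ have type $(k,n-k)$. Then $(\mathrm{CT}_{P*}R\mathcal F)_e=0$ for $e\ll0$.*

*Proof.* By Lemma 8.2 and (1), there is an $e_0$ such that
$$\operatorname{Hom}(T_{\mathcal L}\mathrm{Eis}_PS',R\mathcal F)=0\quad\text{for all }S'\text{ supported in degrees }e\le e_0. \tag{10}$$
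Let $S$ be compact, supported in degrees $e\le e_0$. We show that $\operatorname{Hom}(\mathrm{Eis}_PS,R\mathcal F)=0$.

This complex equals $\operatorname{Hom}(c\,\mathrm{Eis}_PS,\mathcal F)$, so its cohomology groups are finitely generated over $Z$. Replacing $\mathcal F$ by $\kappa_\varphi\otimes\mathcal F$ preserves (10). By Nakayama's lemma, we may therefore assume that $\mathcal F$ is supported over a single $\varphi$.

Use the kernels of §4. Write $\mathcal K_{\le0}$ for the extension by zero of the restriction of $\mathcal K$ to the open locus $\{\mu_1\le0\}$. Starting from the unit kernel $\mathcal K_0$, define
$$\mathcal K_{j+1}=(\mathcal K_j*\mathcal C)_{\le0},\qquad B_j=\mathrm{Eis}_{\mathcal K_j}(S).$$
The map $\mathcal K_j\to\mathcal K_j*\mathcal C$ factors through $\mathcal K_{j+1}$. So we get a factorization
$$B_j\to B_{j+1}\to T_{\mathcal C}B_j .$$
By Lemmas 4.1 and 7.1, the object $B_j$ is filtered by objects
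$$\mathrm{Eis}_P(T_VS)[l],\qquad l\ge j, \tag{11}$$
where $V\in\operatorname{Rep}\widehat M$ has central weight $\mu$ with $\mu_1\le0$.

By (10) and (11), $\operatorname{Hom}(T_{\mathcal L}B_j,R\mathcal F)=0$. So every map from $B_j$ to a shift of $R\mathcal F$ extends to $T_{\mathcal C}B_j$, and hence to $B_{j+1}$. Thus every such map from $B_0=\mathrm{Eis}_PS$ extends to $B_\infty=\operatorname{colim}B_j$. It remains to show that $\operatorname{Hom}(cB_\infty,\mathcal F)=0$.

Fix $\rho\in\operatorname{Rep}H$. The object $B=Ri_*\rho$ is compact by Lemma 8.1. By (1) and (I3), the part of $\mathrm{CT}_{P*}B$ in degrees $e\le e_0$ is compact. By Künneth and Theorem A in ranks $k$ and $n-k$, the complexes $\operatorname{Hom}(T_VS,\mathrm{CT}_{P*}B)$ are therefore bounded below, uniformly in the $V$ occurring in (11).

So $\operatorname{Hom}(B_j,B)$ lies in degrees $\ge j-C$, with $C$ independent of $j$. Consequently
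$$\operatorname{Hom}(cB_\infty,i_*\rho)=\lim_j\operatorname{Hom}(B_j,B)=0 .$$
This holds for all $\rho$, so $i^*cB_\infty=0$. Lemma 2.1 gives $\operatorname{Hom}(cB_\infty,\mathcal F)=0$. ∎

### 8.3. End of the proof of Theorem A

Let $\mathcal F$ be coherent. We may assume that it has a single central weight. Then $R\mathcal F$ is supported in a single degree. Choose $e_0$ such that the vanishing in Proposition 8.3 holds for all $e\le e_0$ and all $k$.

Suppose $E_b=E_-\oplus E_+$, where both summands are nonzero and all slopes of $E_-$ are smaller than those of $E_+$. The functor $i_{b\sharp}$ is computed by the chart of filtered bundles whose graded pieces are semistable of increasing slopes [FS, V.3–V.4]. So, up to shift and twist, it factors through $\mathrm{Eis}_P$ in degree $e=\deg E_-$, with $k=\operatorname{rk}E_-$. Hence $i_b^*R\mathcal F=0$ whenever $\deg E_-\le e_0$.

Only finitely many Harder–Narasimhan polygons of the given degree have $\deg E_->e_0$ at every vertex. So $R\mathcal F$ has finitely many nonzero stalks.

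For an open pro-$p$ subgroup $K\subset G_b(F)$, we have
$$(i_b^*R\mathcal F)^K=\operatorname{Hom}\big(c\,i_{b\sharp}\,\text{c-Ind}_K^{G_b(F)}\Lambda,\ \mathcal F\big).$$
By Theorem 7.4 and (I6), this is bounded, with finitely generated cohomology over $Z$. Only finitely many Bernstein blocks occur. So $i_b^*R\mathcal F$ is a bounded complex with finitely generated cohomology. It is compact, because smooth representations in characteristic zero have finite global dimension.

By (I1), $R\mathcal F$ is compact. Hence $\mathcal F=cR\mathcal F$ lies in $\mathcal I$. Together with Theorems 6.2 and 7.4, this proves Theorem A in rank $n$ and completes the induction. ∎
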